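\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\Z}{\mathbb Z}
\newcommand{\sL}{\mathsf L}\newcommand{\sR}{\mathsf R}\newcommand{\sF}{\mathsf F}
\newcommand{\sB}{\mathsf B}\newcommand{\sh}{\mathsf h}\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}
\begin{document}

\title[Curvature of the limit shape]{Pulling polymers apart: curvature of the limit shape in non-integrable last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The KPZ exponents $1/3$ and $2/3$ express a balance between a Brownian weight profile and a curved limit shape. We establish both features for the corner growth model whose weights have a log-concave density on $[0,\infty)$ with an exponential tail, a class that contains every Gamma law of shape at least one. The shape function is twice continuously differentiable, and its second derivative is negative in every direction. In every direction, the passage time has variance of order exactly $n^{2/3}$. No exact formula is used. Moving two polymer endpoints apart has an effect that is concentrated where the polymers branch, and a Harnack inequality shows, with a rate, that the size of this effect does not depend on the large-scale geometry. Weight profiles are therefore Brownian up to an error that is summable over dyadic scales, and this summability yields the curvature.
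\end{abstract}
\maketitle

\section{Introduction}

\subsection{KPZ universality and curvature}
Let a cluster grow in a quadrant, each site joining it after a random wait that starts when its left and lower neighbours are both present. At late times the cluster has a deterministic shape. Its fluctuations are predicted to lie in the Kardar--Parisi--Zhang (KPZ) class, for a simple reason. When the endpoint of an optimal path of length $n$ is moved by $x$, its weight should change randomly by $x^{1/2}$, because the weight profile is Brownian. It should also lose a deterministic amount $x^2/n$, because the shape is curved. These effects balance at $x=n^{2/3}$, where both have order $n^{1/3}$.

\subsection{Probabilistic techniques and earlier work}
In solvable models the first ingredient is well understood. Building on the Brownian Gibbs property \cite{CH}, Hammond \cite{H} used the coalescence of polymers to carry Brownian regularity from one special initial condition to general ones. Stronger comparisons followed in \cite{CHH,SV,D,TS}. A stated aim of \cite{H} is to reach far into the KPZ class by probabilistic arguments from a small algebraic input. This article dispenses with that input.

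The second ingredient is a long-standing problem. For exponential or geometric weights, the shape is explicit and the fluctuations are known \cite{R,J,BCS}. For general weights, curvature has served as an unproved hypothesis, from \cite{N} to \cite{GH}. Martin \cite{M} found the asymptotics of the shape at the axes. Recently, a manuscript of OpenAI \cite{O} treated strict convexity and differentiability in exponential first passage percolation, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} proved differentiability for the corner growth model with general weights. It is remarked in \cite{X} that the proof of strict convexity also adapts. These first-order properties do not determine the exponents. Alevy and Krishnan \cite{AK} approached the Brownian ingredient through correlations of adjacent Busemann increments.

\subsection{The corner growth model}
Let $\omega(x,t)$, $(x,t)\in\Z^2$, be independent with a common law of mean $\mu$. We assume throughout that
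\begin{equation}\label{hyp}
\text{$\omega\ge0$ has a log-concave density, and $\PP(\omega>x)\ge e^{-Cx}$ for all large $x$.}
\end{equation}
Examples are the Gamma laws of shape at least one and all finite sums of independent exponentials. For $s<t$, let $M(x,s;y,t)$ be the largest sum of weights on an up-right lattice path from $(x,s+1)$ to $(y,t)$, or $-\infty$ if there is no such path. The shape function is
$$\gamma(\xi)=\lim_n n^{-1}M(0,0;\lfloor\xi n\rfloor,n),\qquad \xi\ge0 .$$

\subsection{The main result: the shape is curved in every direction}

\begin{theorem}\label{t.main}
The function $\gamma$ is twice continuously differentiable on $(0,\infty)$, and $\gamma''(\xi)<0$ for every $\xi>0$.
\end{theorem}

The exponents follow, with no logarithmic or slowly varying correction.

\begin{theorem}\label{t.var}
Let $\xi>0$ and $M_n=M(0,0;\lfloor\xi n\rfloor,n)$. There are $c,C>0$ such that, for large $n$,
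$$cn^{2/3}\le\operatorname{Var}M_n\le Cn^{2/3},\qquad cn^{1/3}\le n\gamma(\xi)-\E M_n\le Cn^{1/3}.$$
For $1\le R\le n^c$, with probability at least $1-Ce^{-R^c}$, we have $|M_n-n\gamma(\xi)|\le Rn^{1/3}$ and the optimal path stays within $Rn^{2/3}$ of the segment that joins its ends.
\end{theorem}

For $m>\mu$, the \emph{flat profile} of slope $m$ is $h^m_t(y)=\max_x\big(mx+M(x,0;y,t)\big)$. The next result concerns the class of initial conditions used in \cite{H}.

\begin{theorem}\label{t.bm}
Let $\xi>0$ and $m=\gamma'(\xi)$.
\begin{enumerate}
\item There is $\sigma\in(0,m]$ such that, as $N\to\infty$ with $t\ge N^2$, the process $x\mapsto N^{-1/2}\big(h^m_t(\lfloor Nx\rfloor)-h^m_t(0)-mNx\big)$ converges in law, locally uniformly, to two-sided Brownian motion of variance $\sigma^2$.
\item For $\Psi,\e>0$ there is $\eta>0$ such that the following holds for large $n$. Suppose that $f(x)-mx$ is at most $\Psi n^{1/3}(1+|x|n^{-2/3})$ for all $x$, and at least $-\Psi n^{1/3}$ for some $|x|\le\Psi n^{2/3}$. With probability at least $1-\e$, the profile $\max_x(f(x)+M(x,0;y,n))$ differs by a constant, on $|y-\xi n|\le\eta n^{2/3}$, from the flat profile of slope $m$ begun at time $-n^2$.
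\end{enumerate}
\end{theorem}

We do not identify the limit law of $M_n$, and we do not treat bounded weights. The tail bound in \eqref{hyp} is used only in Proposition~\ref{p.lower}.

\section{A geometric view: profiles, slack and the cut}

\subsection{Profiles and slack}
A profile $h$ evolves forwards in time, and a profile $g$ backwards, by
$$h_t(y)=\max_x\big(h_s(x)+M(x,s;y,t)\big),\qquad g_s(x)=\max_y\big(M(x,s;y,t)+g_t(y)\big).$$
Thus $h_{t+1}(z)=\omega(z,t+1)+h_t(z)\vee h_{t+1}(z-1)$ and $g_t(z)=\omega(z,t+1)+g_{t+1}(z)\vee g_t(z+1)$. Rotation of the lattice gives each forward statement a backward counterpart, which we use without comment. Maximizing paths are almost surely unique; as in \cite{H}, we call them \emph{polymers}.

Suppose given an initial $h$ and a terminal $g$, independent of the weights between them. The \emph{value} of a path is the sum of its weights and of the two rewards at its ends. The best value is $\sF=\max_z(h_t(z)+g_t(z))$, for any $t$. The \emph{slack} of a path is $\sF$ minus its value, and the slack of a \emph{site} $(z,t)$ is $\sF-h_t(z)-g_t(z)$.

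\subsection{The cut}
Divide the terminal line at an integer $\iota$ into a left part $z\le\iota$ and a right part, on which $g\not\equiv-\infty$. Given $\iota_{t+1}$, let $\iota_t$ be the largest $z\le\iota_{t+1}$ with $g_{t+1}(z)\ge g_t(z+1)$, or $-\infty$ if there is none. The polymer from $(z,t)$ ends on the left precisely when $z\le\iota_t$; we then call the site a left site. The \emph{cut} $\iota_t$ is a competition interface in the sense of \cite{FP}. Set
$$\sL_t=\max_{z\le\iota_t}(h_t+g_t)(z),\qquad \sR_t=\max_{z>\iota_t}(h_t+g_t)(z),\qquad \sL^\pm_t=\max_{z\le\iota_t}\big(h_t(z\pm1)+g_t(z)\big).$$
Both $\sL_t$ and $\sR_t$ are non-decreasing in $t$, their maximum is $\sF$, and
\begin{equation}\label{e.R}
\sR_{t+1}=\sR_t\vee\big(h_{t+1}(\iota_t)+g_t(\iota_t+1)\big).
\end{equation}
Write $d_t$ for the slack of $(\iota_t,t+1)$.

\subsection{Two detectors of branching}
For a tolerance $\kappa\ge1$, put
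$$A^\kappa_t=2\kappa^{-2}(\kappa-\sF+\sR_t)^+\one(\sL_t>\sR_t),\qquad \nu^\kappa_t=A^\kappa_{t+1}-A^\kappa_t\ge0 .$$
By \eqref{e.R}, $\nu^\kappa_t=0$ unless $d_t\le\kappa$. We will often add a \emph{level} $\ell\in\mathbb R$ to the right part of the terminal profile. Let $\ell^*$ be the level at which the two sides tie. At the terminal time, $\ell\mapsto A^\kappa$ is a probability density on $[\ell^*-\kappa,\ell^*]$. In particular,
\begin{equation}\label{e.one}
\int\sum_t\nu^\kappa_t\,d\ell\le1 .
\end{equation}

The second detector records the effect of pulling the two sides apart. For $m\ge0$, put
$$Q_t=(\sL^-_t+m)\vee\sR_t,\qquad \hat Q_t=\max_{z\le\iota_t}\big(h_{t+1}(z-1)+g_{t+1}(z)+m\big)\vee\sR_t,\qquad \chi_t=Q_{t+1}-\hat Q_t\ge0 .$$

\begin{lemma}\label{l.chi}
$\E\chi_t=\E Q_{t+1}-\E Q_t$.
\end{lemma}
\begin{proof}
Condition on $h_t$, $g_{t+1}$ and $\iota_{t+1}$. The event $\{\iota_t=z\}$ depends only on the weights of row $t+1$ to the right of $z$. Delete $\omega^*=\omega(\iota_t,t+1)$, and move each weight on its left one step to the right. The new row is i.i.d.\ and independent of $\omega^*$. It gives the same $\iota_t$ and $\sR_t$, and its value of $Q_t$ is $\hat Q_t$.
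\end{proof}

\subsection{Standard facts}
For $m>\mu$, let $H(m)=\sup_\xi(\gamma(\xi)-m\xi)$. This function is finite, convex, non-increasing and at least $\mu$. By \cite{M}, $\gamma(\xi)-\mu\xi$ grows like $\xi^{1/2}$, so $H(\mu+)=\infty$. The shape theorem \cite{M}, with a union bound over paths for $x\ll-n$, gives $\E h^m_t(0)/t\to H(m)$. It also gives, in probability,
\begin{equation}\label{e.shape}
\max\big\{M(x,s;y,t)-m(y-x)-H(m)(t-s):\ 0\le s<t\le Cn,\ |y|\le Cn\big\}\le o(n).
\end{equation}

Polymers are ordered as their endpoints are. We use Harris's inequality, and two further inequalities.

\emph{Pr\'ekopa's theorem} \cite{P}. If $\Gamma$ is a maximum of affine functions of the weights and $\mathcal C$ is a convex event, then $y\mapsto\PP(\mathcal C,\Gamma\le y)$ is log-concave.

\emph{The BK inequality} \cite{BK}. Consider a maximum, over $k$-tuples of disjoint paths, of increasing functions of their $k$ weights. It increases stochastically if the $i$th path reads its weight from the $i$th of $k$ independent environments. (Split one weight at a time; each tuple uses it at most once.)

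\section{Branch points: a rough guide to the proof}

Suppose that widening a gap in the support of $g$ by one site changes $\E\max(h+g)$ just as an independent Gaussian increment across the gap would. Then $h$ is Brownian. By Lemma~\ref{l.chi}, the first change is the mean of $\sum_t\chi_t$. The second is proportional to the density of $\ell^*$, which is approximately the mean of $\sum_t\nu^\kappa_t$. Both sums are concentrated where the polymers to the two sides branch. So we must show that their ratio does not depend on $g$. In solvable models, identities that tie increments to coalescence in this way hold exactly, by Gaussian integration by parts \cite{GQ,GQX}.

Section~\ref{s.walk} bounds the ratio above and below by constants. Section~\ref{s.tools} deduces that each length $b$ has a natural time $\tau(b)$, over which polymers behave in the expected way, although $\tau$ is not yet known. In Section~\ref{s.harnack} we show that, around a potential branch point, the environment has a fixed chance of reproducing one reference configuration. This is a Harnack inequality. As in Moser's argument \cite{Mo}, it reduces the oscillation of the ratio by a fixed factor at each of many scales. The conclusion is akin to the ratio limit theorems for arm events in critical percolation \cite{GPS}.

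Finally, Section~\ref{s.final} expresses $H$ as a Gaussian average, up to a small error. Such an average is smooth and strictly convex. Hence the second difference quotient of $H$ barely changes when its step is halved, and the changes are summable.

\section{Two comparisons with random walk}\label{s.walk}

Constants $c,C>0$ may change from line to line, and are uniform for $m$ in a compact subset of $(\mu,\infty)$. By \eqref{hyp}, the hazard rate of $\omega$ is non-decreasing and bounded.

\begin{proposition}\label{p.upper}
Let $h=h^m$, and let $\zeta$ be an independent exponential variable of mean $m$. For any terminal profile and cut,
\begin{equation}\label{e.Omega}
\E\sF\le\E Q_t\le\E\big[(\sL_t+m-\zeta)\vee\sR_t\big].
\end{equation}
If $W$ is the two-sided random walk with steps distributed as $\zeta$, then for any profile $g$,
\begin{equation}\label{e.walk}
\E\max(h^m_t+g)\le\E h^m_t(0)+\E\max(W+g).
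\end{equation}
\end{proposition}
\begin{proof}
We may assume that the terminal profile has finite support. We first show that $\E[\sL^+_t\vee\sR_t]$ is non-decreasing in $t$. Condition on $h_t$, $g_{t+1}$ and $\iota_{t+1}$. For $y\le\iota_{t+1}$, let $E_y=\{\iota_t\le y\}$ and
$$k=h_{t+1}(y)\vee h_t(y+1),\qquad\alpha=g_{t+1}(y),\qquad\beta=g_{t+1}(y+1)\vee g_t(y+2),$$
$$\phi(x)=(k+x)\vee\max_{z<y}\big(h_{t+1}(z+1)+g_{t+1}(z)\big)\vee\max_{z\ge y+2}(h_t+g_t)(z).$$
None of these depends on $\omega=\omega(y+1,t+1)$. Put $P_y=\phi(\omega+\alpha\vee\beta)$. The recursions for $h$ and $g$ give three facts.
\begin{itemize}
\item For $y=\iota_{t+1}$, we have $P_y=\sL^+_{t+1}\vee\sR_{t+1}$.
\item On $E_{y-1}=E_y\cap\{\beta+\omega>\alpha\}$, we have $P_{y-1}=\phi(\beta+\omega)$.
\item On $\{\iota_t=y\}$, replace the weight at each $z<y$ by that at $z+1$, and the weight at $y$ by a fresh $\omega'$. This preserves the law and turns $\sL_t^+\vee\sR_t$ into $\phi(\alpha+\omega')$. Here we use $h_t(y+1)+\beta+\omega\le k+\alpha$ and $\omega'\ge0$.
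\end{itemize}
If $\alpha>\beta$, then $\beta+\omega$ conditioned to exceed $\alpha$ is stochastically smaller than $\alpha+\omega'$, since the hazard rate is non-decreasing. Hence
$$\E[P_y;E_y]\ge\E[P_{y-1};E_{y-1}]+\E[\sL^+_t\vee\sR_t;\,\iota_t=y];$$
the case $\alpha\le\beta$ contributes equally to both sides. Summing over $y$, with Fatou's lemma on $\{\iota_t=-\infty\}$, proves the monotonicity.

Now $\sL_0^+=\sL_0+m$, so $\E[\sL_t^+\vee\sR_t]\ge\E\sF+m\PP(\sL_t>\sR_t)$. Add $x$ to the left part of $g_t$ and write $\varphi(x)=\E[(\sL_t+x)\vee\sR_t]$. The lower bound becomes $\varphi(x)+m\varphi'(x)$, whose mean at $x=-\zeta$ is $\varphi(0)$. Thus
\begin{equation}\label{e.push}
\E\sF\le\E\big[(\sL^+_t-\zeta)\vee\sR_t\big].
\end{equation}
Apply this with the left part of $g_t$ moved one step left and raised by $m$, to get the second bound in \eqref{e.Omega}. The first follows from Lemma~\ref{l.chi} and $Q_0=\sF$. For \eqref{e.walk}, apply \eqref{e.push} repeatedly, with the cut at the leftmost point of the support, until the support is one point.
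\end{proof}

Write $\bar h(z)=h^m_t(z)-h^m_t(0)-mz$. By \eqref{e.walk}, $\E(\max_{|z|\le r}\bar h(z)-y)^+$ is at most its counterpart for the centred walk. So, uniformly in $t$,
\begin{equation}\label{e.gauss}
\PP\big(\max_{|z|\le r}\bar h(z)\ge y\big)\le C\exp\{-c(y^2/r\wedge y)\}.
\end{equation}
By stationarity, the same bound holds for each $-\bar h(z)$. Call a profile $f$ \emph{$(b,R)$-regular at $z$} if
$$|f(z')-f(z)|\le R\sqrt b\,\big(1+|z'-z|/b\big)\quad\text{for all }z'.$$
By dyadic chaining, for any $b\ge1$,
\begin{equation}\label{e.reg}
\PP\big(\text{$\bar h$ is not $(b,R)$-regular at $0$}\big)\le Ce^{-cR}.
\end{equation}

\begin{proposition}\label{p.lower}
There is $p\in(0,1)$ such that, if $V$ is an independent two-sided random walk with centred Bernoulli$(p)$ steps, then for all $s$,
$$\E\max_x\big(V(\lfloor x/2\rfloor)+mx+M(x,0;0,s)\big)\le sH(m)+m .$$
\end{proposition}
\begin{proof}
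Define $Q$ and $\chi$ with a parameter $m'\in[0,m]$. In the proof of Lemma~\ref{l.chi}, condition also on the new row. Let $\sF^0$ be the value of $\sF$ when $\omega^*$ is set to zero, and write the second term in \eqref{e.R} as $\sF^0-d+\omega^*$. Since $h_{t+1}$ is non-decreasing, $\hat Q_t\le\sF^0+m$, and so $\chi_t\ge(\omega^*-d-m)^+$. Also $\nu^1_t/2\le\one(\omega^*>d-1)$. The hazard rate is bounded, so $\E\chi_t\ge p\,\E\nu_t^1/2$ for a constant $p<\mu\wedge1$.

Take $m'=m-p$, and let $h_0$ be a random walk with steps $m'+\eta$, where $\eta$ is Bernoulli$(p)$. Then $\E Q_0=\E[(\sL_0-\eta)\vee\sR_0]$ for a fresh $\eta$. The increments in $t$ of $\E[(\sL_t-\eta)\vee\sR_t]$ equal $p\,\E\nu^1_t/2$. Hence
$$\E\big[(\sL^-_t+m')\vee\sR_t\big]\ge\E\big[(\sL_t-\eta)\vee\sR_t\big]\quad\text{for all }t .$$
Let $g$ be supported on even sites. Use this inequality to close each gap from length two to length one, and then use Jensen's inequality to replace $h_t$ by its mean. This gives
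$$\E\max(h_t+g)\ge\E h_t(0)+\E\max_{x\text{ even}}\big(V(x/2)+mx+g(x)\big).$$
With $g=M(\cdot,t;0,t+s)$, the last term is at most $\E h_{t+s}(0)-\E h_t(0)$ for every $t$. Since $h_0$ has asymptotic slope $m$, we have $\E h_t(0)/t\to H(m)$, so this term is at most $sH(m)$. Admitting odd $x$ adds at most $m$, because $M$ is non-increasing in $x$.
\end{proof}

\section{Important tools: the natural scale, spikes and coalescence}\label{s.tools}

\subsection{Coordinates}
Fix $m$, and a subgradient $-v$ of $H$ at $m$. Put
$$\sh(\theta)=H(m+\theta)-H(m)+v\theta\ge0,\qquad D(\delta)=D_m(\delta)=\sh(\delta)+\sh(-\delta).$$
The \emph{position} of a site $u=(x,t)$ is $x-vt$, with absolute value $|u|$. From now on we name sites by their positions and ignore rounding. The displacement $\Delta$ of a path is its change of position, and its \emph{width} is the diameter of its set of positions. The \emph{weight} of a path from $(x,s)$ to $(y,t)$ is now normalized by subtracting $m(y-x)+H(m)(t-s)$. The best weight between sites is $T(u,u')$. Profiles are normalized accordingly, which alters neither slack nor the cut. At slope $m+\theta$, the weight would instead be
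\begin{equation}\label{e.tilt}
T-\theta\Delta-\sh(\theta)(t-s).
\end{equation}
Let $J_t=h^m_t(0)-tH(m)$ be the weight of the line-to-point polymer of duration $t$, so that $\E J_t/t\to0$. In \emph{units of scale $b$}, positions are divided by $b$ and weights by $\sqrt b$. We write $\delta=b^{-1/2}$ and always take $b$ large.

\subsection{Tail bounds}
\begin{lemma}\label{l.tail}
If $y>0$ and $y\ge tD(\delta)$, then $\PP(J_t\ge y)\le e^{-c\delta y}$.
\end{lemma}
\begin{proof}
From position $0$ at time $nt$, follow line-to-point polymers of duration $t$ backwards $n$ times, forming a path $\pi$. Condition on all $n$ having weight at least $y$. They remain i.i.d., with mean weight $y'\ge y$ and some mean displacement $w$. Given $\pi$ and its weights, the other weights are conditioned on a decreasing event. So \eqref{e.shape} still holds for paths that avoid $\pi$.

Choose $\theta=\pm\delta$ with $\theta w+t\sh(\theta)\le tD(\delta)/2$, and put $r=-ny/\theta$. Let $f$ be the normalized flat profile at time $nt$, so that $f(0)\ge ny$. A path to $r$ that avoids $\pi$ has weight at most $o(n)$. Suppose instead that it last leaves $\pi$ at time $(n-j)t$. Its earlier part has weight at most $f(0)-jy'+o(n)$. By \eqref{e.shape} and \eqref{e.tilt}, its later part has weight at most $\theta(jw+r)+jt\sh(\theta)+o(n)\le jy-ny+o(n)$. So $f(0)-f(r)\ge ny-o(n)$ with conditional probability tending to one. By \eqref{e.gauss}, $\PP(J_t\ge y)^n\le Ce^{-cn\delta y}$. Let $n\to\infty$.
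\end{proof}

\begin{lemma}\label{l.box}
Suppose that $tD(\delta)\le\sqrt b$. In units of scale $b$, each of the following exceeds $R$ with probability at most $Ce^{-cR}$: the quantity $|J_t|$; the width of its polymer; and
$$Y=\max\big\{T(u,u')+|\Delta|/2:\ |u|\le1,\ u,u'\text{ have times in }[0,t]\big\}.$$
\end{lemma}
\begin{proof}
The hypothesis also holds for $(m\pm\delta/2,\delta/2)$ in place of $(m,\delta)$. By Lemma~\ref{l.tail} and \eqref{e.tilt}, the maximum $U$ of $T+|\Delta|/2$, over paths from time $0$ to a given site at time $t$, has an exponential upper tail. By \eqref{e.walk}, for every $s$,
$$\E J_{s+t}-\E J_s\le C+\E\max\big(T+|\Delta|/4\big)\le C+(\E J_t+\E U)/2 .$$
Since $\E J_s/s\to0$, we get $\E J_t\ge-C$, and so $\E|J_t|\le C$. The distribution function of $J_t$ is log-concave, so its lower tail is exponential. The displacement of its polymer is at most $2(U-J_t)$.

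To treat intermediate times we use the following \emph{extension argument}. Suppose that, with probability $q$, some pair $u,u'$ has a property determined by the rows between them. Take such a pair with $u$ as late as possible. The line-to-point polymer from time $0$ to $u$ uses fresh rows, so it has bounded weight and displacement with conditional probability at least $1/2$. Among the pairs that can be so extended, take one with $u'$ as early as possible, and extend it forwards to time $t$ in the same way. Both extensions exist with probability at least $q/4$.

This reduces the tail of $\max_{|u|\le1}T(u,u')$ to that of the best point-to-line weight from $[-C,C]$ at time $0$. The latter is exponential by \eqref{e.gauss}. Applying this at slopes $m\pm\delta/2$, whose positions differ from ours by at most $2$, bounds $Y$. If the polymer for $J_t$ reaches distance $k$, then $J_t\le Y'+Y''+1-k/2$ for two rotated translates of $Y$. A sum over $k$ bounds the width.
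\end{proof}

\subsection{The natural time scale}
\begin{proposition}\label{p.double}
For small $\delta$, we have $0<D(2\delta)\le CD(\delta)$.
\end{proposition}
\begin{proof}
Suppose that the upper bound fails. Along a sequence with $\delta\to0$, we may then choose $t$ with $tD(\delta)/\sqrt b\to0$ and $tD(2\delta)/\sqrt b\to\infty$. Work in units of scale $b$. Lemma~\ref{l.box} applies up to time $kt$ for every fixed $k$, with constants that do not depend on $k$.

\emph{Step 1: for any $s\le t$, both $J_s$ and its displacement tend to zero in probability.}
Suppose that $\PP(J_s\ge\e)\ge\e$. Then $k$ consecutive point-to-line polymers gain $k\e$ with probability at least $\e^k$. Among many independent trials in successive time intervals, one is likely to succeed. This contradicts the bound on $Y$, so $J_s^+\to0$.

Let $Z$ be the best point-to-line weight of duration $s$ from $[-A,A]$. By \eqref{e.gauss}, $Z^+\to0$. For a large constant $A$, with probability at least $1/2$, the point-to-line polymer of duration $ks$ stays in $[-A,A]$ and has weight at least $-A$. So a sum of $k$ independent copies of $Z$ is at least $-A$ with probability at least $1/2$. Chebyshev's inequality gives $\liminf\E Z\ge0$, whence $Z\to0$. If $\PP(J_s\le-\e)\ge\e$, then \eqref{e.gauss} and Harris's inequality would keep $\PP(Z\le-\e/2)$ away from zero. Thus $J_s\to0$.

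Finally, $k$ consecutive polymers have weight $o(1)$, so the sum of their $k$ i.i.d.\ displacements is at most $2Y+o(1)$ in absolute value. Since $k$ is arbitrary, the displacements tend to zero.

By Step 1 and the extension argument, $T(u,u')\le o(1)$ uniformly over bounded $u$ and times in $[0,t]$.

\emph{Step 2: for fixed $S$, with probability tending to one, no pair with $|u|\le1$ and $1\le|\Delta|\le3$ has $T(u,u')\ge-S$.}
Otherwise, by extension, there is with probability bounded below a path from time $0$ to time $t$ of weight at least $-S-o(1)$ and with $1-o(1)\le|\Delta|\le4$. Choose $y\in\frac14\Z$ between its endpoint positions and at least $1/4$ from each. The line-to-point polymer ending at $y$ meets this path. Exchanging their tails gives a path to $y$ of weight at least $-S-o(1)$ that starts at least $1/4$ from $y$. The increment of $V$ between the two starting points exceeds $S+1$ with probability bounded below. Since $\E J_t\to0$, this contradicts Proposition~\ref{p.lower}.

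\emph{Step 3: a finite-size criterion, as in \cite{Ke}.}
Choose $\theta=\pm2\delta$ with $t\sh(\theta)/\sqrt b\to\infty$. Cut any path into disjoint pieces, each of which ends when it has lasted $t/2$ or moved by $1$. Tile the plane by boxes of size $1\times t/2$. Let $X$ be the largest weight \eqref{e.tilt} of a piece that starts in a given box. By Steps 1 and 2, $X\to-\infty$ in probability, while $X\le Y+C$. So $\E e^{cX}\to0$. There are at most $C^k$ sequences of boxes for $k$ pieces from the origin. By the BK inequality, the probability that some $k$ such pieces have total weight at least $-k$ is at most $2^{-k}$. Thus the line-to-point weight at slope $m+\theta$ decreases linearly in time, contrary to the definition of $H(m+\theta)$.

The upper bound shows that a maximal interval on which $H$ is affine has no endpoint in $(\mu,\infty)$. Since $H(\mu+)=\infty$, there is no such interval, and $D>0$.
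\end{proof}

Now $D_m(\delta)=\int(\delta-|x-m|)^+H''(dx)$, so $H''$ is locally a doubling measure. Such a measure gives comparable masses to adjacent intervals of equal length, and so loses a fixed fraction of its mass when an interval is halved. Define $\tau(b)=\lfloor\sqrt b/D(b^{-1/2})\rfloor$. For $R\ge1$, with $R\delta$ small in the first bound, we obtain
\begin{equation}\label{e.scale}
cR^{1+c}\le\frac{\sh(\pm R\delta)}{D(\delta)}\le CR^C,\qquad cR^{1+c}\le\frac{\tau(Rb)}{\tau(b)}\le CR^C .
\end{equation}

\subsection{Regularity of profiles}
Write $f^\theta(y)=\max_x\big(\theta x+T((x,0),(y,t))\big)$ for the flat profile of slope $m+\theta$ in our normalization.

\begin{proposition}\label{p.kernel}
Let $2\le R\le b^c$ and $t\le4\tau(b)$. Outside probability $Ce^{-cR}$, the following hold in units of scale $b$.
\begin{enumerate}
\item $T(u,u')\le R^C+|u|-R|\Delta|$ for all $u,u'$ with times in $[0,t]$.
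\item For each site $z$ at time $t$, the line-to-point polymer ending there has weight at least $-R-|z|$ and width at most $R+|z|$.
\item Suppose that $t\ge\tau(b)/4$, and let $\theta=R^C\delta$. The polymers of $f^\theta$ that end in $[-R,R]$ start to the right of this interval, and those of $f^{-\theta}$ start to its left. For $x,y\in[-R,R]$, the increments of $y\mapsto T((x,0),(y,t))$ lie between those of $f^{-\theta}$ and $f^\theta$, and $T((x,0),(y,t))\ge-R^{C'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), apply Lemma~\ref{l.box} at slopes $m\pm R\delta$ and scale $R^Cb$, with threshold $R+|k|$ in the $k$th box, and use \eqref{e.tilt} and \eqref{e.scale}. Part (2) follows by a similar union bound from Lemma~\ref{l.box} and \eqref{e.reg}.

For (3), let $\theta=R_1\delta$. In unscaled terms, $Z=t\sh(\theta)\ge cR_1^{1+c}\sqrt b$. Put $\delta'=c\sqrt{\theta/Z}$. By convexity and \eqref{e.scale}, $tD_{m+\theta}(\delta')\le C\delta'Z/\theta\le1/\delta'$. So Lemma~\ref{l.box} and \eqref{e.tilt} give $f^\theta(y)-\theta y\ge Z/2$ at $y=-Rb$, outside probability $Ce^{-cR_1}$. Starting points $x\le Rb$ contribute at most $(2RR_1+R)\sqrt b$, which is less than $Z/2$ when $R_1$ is a large power of $R$. The slope $-\theta$ is handled likewise. Ordering of polymers and exchange of tails now give the bounds on increments, as in \cite{CP}. The same bounds hold in the variable $x$. With \eqref{e.reg} and part (2), they give the lower bound on $T$.
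\end{proof}

\begin{corollary}\label{c.smooth}
With the same parameters and probability, the following hold for every profile $f$ that is $(b,R)$-regular at the origin at time $0$.
\begin{enumerate}
\item $|f_t(z)-f(0)|\le R^C(1+|z|)$, and the polymer ending at $z$ has width at most $R^C+|z|/2$. In the backward version, a cut that starts at the origin stays within $8R^C$ of it.
\item Let $t\ge\tau(b)/4$, $b'\le bR^{-C}$ and $\rho\ge4$. Then $f_t$ is $(b',\rho)$-regular at each site of $[-R,R]$ at which two particular centred flat profiles are $(b',\rho/2)$-regular.
\end{enumerate}
\end{corollary}
\begin{proof}
Proposition~\ref{p.kernel}(2) gives $f_t(z)-f(0)\ge-3R^2-3R|z|$. Split any path at its two extreme positions and apply Proposition~\ref{p.kernel}(1) with $20R$. This gives the upper bound and the bound on the width. The cut lies between the polymers from $\pm4R^C$. For part (2), the starting points of the polymers to $[-2R,2R]$ are polynomially bounded. So the increments of $f_t$ there lie between those of $f^{\pm\theta}$, where $\theta=R^C\delta\le b'^{-1/2}$. At larger distances, part (1) suffices.
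\end{proof}

\subsection{Spikes}
\begin{lemma}\label{l.gain}
Let $\tau(b)/4\le t\le4\tau(b)$. In units of scale $b$, let $Z$ be the best point-to-line weight of duration $t$ from $[-1,1]$. Then $\E J_t\le-c$, $\PP(Z\le-c)\ge c$ and $\PP(J_t\ge c)\ge c$.
\end{lemma}
\begin{proof}
By Proposition~\ref{p.kernel}, with probability at least $1/2$, some starting point at distance $1$ from the optimal one loses at most $C$. So the walk $V$ in Proposition~\ref{p.lower} raises the mean by at least $c$, and $\E J_t\le-c$. The second claim follows from \eqref{e.gauss} and Harris's inequality.

Suppose that the third fails. Then $Z^+\to0$ along a sequence. The function $\log\PP(Z\le y)$ is concave, so by the second claim it has bounded slope on $[-c/2,\infty)$. Every exponential moment of $Z$ stays bounded, by \eqref{e.gauss} and by Lemma~\ref{l.tail} with multiples of $\delta$. Hence $\limsup\E e^{AZ}\le C/A$. Let $Z_j$ be the best weight from $[0,1]$ to $[j,j+1]$. Then $Z_j\le Z$, and $\E e^{cZ_j}\le Ce^{-c'|j|}$ by Lemma~\ref{l.box}. By Cauchy--Schwarz, $\sum_j\E e^{AZ_j}\le1/2$ eventually, if $A$ is large. Thus $\E e^{AJ_{kt}}\le2^{-k}$, which contradicts $\E J_s/s\to0$.
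\end{proof}

\begin{lemma}\label{l.spike}
Fix $\eta,S>0$. For large $n$, and then large $b$, there is a duration $t\le\tau(b/n)$ with these properties, in units of scale $b$.
\begin{enumerate}
\item With probability at least $e^{-Cn}$, some path crosses $[0,t]$ inside $[-\eta,\eta]$ with weight at least $n^c$.
\item Outside probability $e^{-n^{1+c}}$, every path in $[0,t]$ of width $e\ge\eta$ that visits a site $u$ has weight at most $|u|-S(1+e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e.scale}, there is a small $c_1>0$ with $n\tau(b_1)\le\tau(n^{1-2c_1}b_1)$ for large $n$. Take $b_1=n^{c_1-2}b$ and $t=n\tau(b_1)$. For (1), join $n$ point-to-line polymers, each of weight at least $c\sqrt{b_1}$ and width at most $Cb_1$. For (2), apply Lemma~\ref{l.box} at scale $b_2=n^{-1-c_1}b$, with threshold $c\eta b/b_2+c|k|\sqrt{b_2/b}$ in the $k$th box, and split the path at its extreme positions.
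\end{proof}

\subsection{Coalescence}
\begin{proposition}\label{p.coal}
For $R,\e>0$ there is $\eta>0$ such that the following holds for large $b$ and $\tau(b)/4\le t\le4\tau(b)$. With probability at least $1-\e$, all polymers from $[-Rb,Rb]$ at time $0$ to $[-\eta b,\eta b]$ at time $t$ pass through one vertex.
\end{proposition}
\begin{proof}
We may take $R$ large. We first obtain a probability $p>0$ that does not depend on $R$. Take $\theta$ from Proposition~\ref{p.kernel}(3), and work in units of scale $r=\theta^{-2}$. It suffices to show that the polymers of $f^{\pm\theta}$ ending at $\pm1$ meet with probability at least $2p$.

Place a slab from Lemma~\ref{l.spike} at time $\tau(r)$ before the end. With probability at least $1/2$, independently of the slab, both flat profiles are $(r,C)$-regular at its bottom, and both backward profiles at its top are bounded below on $[-1,1]$ and decay at a large linear rate. Let $q(y)$ be the probability that some path crosses the slab inside $[-1,1]$ with weight at least $y$. When this happens, each of the two polymers crosses the slab along a \emph{high} path: one that starts at some $x$ and has weight at least $y-C+2|x|-C|\Delta|$. By Lemma~\ref{l.spike}(2) and the bound $q(y)\le Ce^{-cy}$, a high path exists with probability at most
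$$\sum_{k\in\Z}q(y-C_0+2|k|)+e^{-n^{1+c}}\le Cq(y-C_0)^{9/10}+e^{-n^{1+c}}.$$
By the BK inequality, two disjoint high paths exist with at most the square of this probability. For any constant $y_0$ and large $n$, some $y\in[y_0,n^c]$ has $q(y)\ge q(y-C_0)^{3/2}$. Otherwise $q$ would decay doubly exponentially, contrary to Lemma~\ref{l.spike}(1). For this $y$, the square is at most $q(y)/2$. So the polymers meet with probability at least $q(y)/4\ge e^{-Cn}/4$.

To raise the probability, choose $k$ with $(1-p)^k$ small, and then $\rho$ with $ke^{-c\rho}$ small. Take scales $r\gg b_1\gg\dots\gg b_{k+1}=\eta b$. By Corollary~\ref{c.smooth}(1), the polymers of $f^{\pm\theta}$ ending at $\pm\eta b$ are likely to lie in $[-\rho^Cb_i,\rho^Cb_i]$ at time $t-\tau(b_i)$, for every $i$. Apply the first part between consecutive windows. This gives $k$ independent chances, each at least $p$, for these polymers to meet.
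\end{proof}

\section{The rough guide elaborated: a Harnack inequality at the branch point}\label{s.harnack}

\subsection{Tame systems and an order on observables}
Let $N$ be large, and put
$$\Lambda=(\log N)^2,\qquad K=\exp\sqrt{\log N}.$$
All scales will be at most $N^2$. An error is \emph{negligible} if its mean absolute value is $O(N^{-A})$ for every $A$. An event holds \emph{w.o.p.} (with overwhelming probability) if the indicator of its complement is negligible.

A \emph{system} consists of initial and terminal profiles and a cut, independent of the weights between them. It is \emph{tame up to scale $B$} on a time interval if the following holds w.o.p.\ at each time $t$ in the interval. The cut, and all sites of slack at most $\sqrt B$, lie within $N^C$ of the origin; and at these sites $h_t$ and $g_t$ are $(b,\Lambda)$-regular for all $1\le b\le B$.

Tameness is verified from \eqref{e.reg} and the following consequence of Corollary~\ref{c.smooth}.
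\begin{itemize}
\item[($*$)] Let a profile be $(B,\Lambda^C)$-regular at every site, and let $B^{-c}\le\vartheta\le C$. After time $\tau(\vartheta B)$, it is w.o.p.\ $(b,\Lambda/2)$-regular at all sites within $N^C$, for all $b\le(\vartheta/\Lambda)^{C'}B$.
\end{itemize}

\begin{lemma}\label{l.tame}
Let a system be tame up to scale $B$, and let $\Lambda^C\le b\le B/\Lambda^C$. The following hold w.o.p.\ in any slab of duration at most $4\tau(b)$.
\begin{enumerate}
\item The cut moves by at most $\Lambda^Cb$. Within distance $\Lambda^Cb$ of the cut, or of a site of slack at most $\sqrt B$, the slack varies by at most $\Lambda^{C'}\sqrt b$.
\item Resample the slab. If a site at one of its ends has slack at most $\sqrt B$ before or after this, its slack changes by at most $\Lambda^C\sqrt b$.
\item $\chi_t\le\Lambda^C\one(d_t\le\Lambda^C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Corollary~\ref{c.smooth}(1) holds w.o.p.\ for all relevant origins and times at once. The best path through a site of small slack meets the ends of the slab at sites of small slack, where the profiles are regular. This gives (1). It also shows that resampling changes $h+g$ at these sites by at most $\Lambda^C\sqrt b$. By symmetry the same bound holds for $\sF$, which gives (2).

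For (3), regularity at scale $1$ gives $\sF-\Lambda^C\le\hat Q_t\le Q_{t+1}\le\sF+m$. If $\chi_t>0$, then $Q_{t+1}$ is attained either by the second term of \eqref{e.R}, or at a site in $(\iota_t,\iota_{t+1}]$. In both cases $d_t\le\Lambda^C$, by (1).
\end{proof}

In this section we truncate $\chi_t$ at the bound in (3). We need two more observables. The \emph{slab of scale $b$} at $t$ is $(t-\tau(b),t+\tau(b)]$. Its \emph{data} are $h$ at the bottom, and $g$ and the cut at the top. We measure positions in it from this cut, and write $\sB=h(0)+g(0)$. Define
\begin{align*}
n^b_t&=\big(\tau(b)\sqrt b\big)^{-1}\one\big(d_s\le\sqrt b\text{ for some }|s-t|<\tau(b)\big),\\
w^{b,R}_t&=\big(\tau(b)\sqrt b\big)^{-1}\one\big(\text{the data are $(b,R)$-regular at $0$, and }\sF\le\sB+R\sqrt b\big).
\end{align*}
For $b\le b'$, we have $n^b\le C(b'/b)^Cn^{b'}$.

For observables $y$ and $y'$, write $y\preceq y'$, \emph{with range $b$}, if
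\begin{equation}\label{e.order}
\E\Big[\sum_{t\in I}y_t\Bigm|\mathcal G\Big]\le\E\Big[\sum_{t\in I^+}y'_t\Bigm|\mathcal G\Big]+\text{negligible}
\end{equation}
for every time interval $I$, in every system that is tame up to scale $Kb$ on $I^{++}$. Here $I^+$ and $I^{++}$ are the $\tau(b)$- and $2\tau(b)$-neighbourhoods of $I$, and $\mathcal G$ records everything but the weights in $I^{++}$. For non-negative observables, such relations can be added and composed, the widths of the neighbourhoods adding. For example, $A^{\sqrt b}\le2/\sqrt b$ gives
\begin{equation}\label{e.nun}
\nu^{\sqrt b}\preceq2n^b .
\end{equation}

\subsection{Regular surroundings are typical}
\begin{lemma}\label{l.good}
For each $A$ there is $R$ such that, for $b\ge\Lambda^C$, with range $\Lambda^Cb$,
$$n^b\preceq w^{b,R}+\sum_{2\le2^i\le\Lambda^C}2^{-Ai}n^{2^ib}.$$
\end{lemma}
\begin{proof}
Take integers $1\ll C_1\ll C_2\ll C_3$ and a large power of two $\rho_0$. Put $\rho_k=\rho_{k-1}^2$, $b_0=b$ and $b_k=\rho_k^{C_3}b_{k-1}$. Let $\Sigma_k$ be the slab of scale $b_k$ at $t$, and let $G_k$ be the event that its data are $(b_k,\rho_k^2)$-regular at $0$. By tameness, $G_k$ holds w.o.p.\ for the first $k$ with $\rho_k\ge\Lambda^C$.

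For dyadic $\rho\ge\rho_k$, call $\Sigma_k$ \emph{$\rho$-typical} if these conditions hold in its units.
\begin{enumerate}
\item[(i)] If $\rho\le\Lambda^C$: Proposition~\ref{p.kernel}(1) holds with $R=20\rho^2$.
\item[(ii)] Each site with $|z|\le\rho^{C_1}$, at time $t+1$ or at an end of $\Sigma_k$ or $\Sigma_{k-1}$, is joined to both ends of $\Sigma_k$ by paths of weight at least $-\rho$ and width at most $\rho$.
\item[(iii)] If $\rho=\rho_k$ and $k\ge1$: restrict paths to the strip $|z|\le\rho^{C_2}$, and consider the best weight from $x$ at an end of $\Sigma_k$ to $y$ at the nearer end of $\Sigma_{k-1}$. For $|x|,|y|\le\rho^{C_1}$, it is at least $-\rho^{C_2}$, and as a function of $y$ on this interval it is everywhere $(b_{k-1},\rho)$-regular.
\end{enumerate}
By Proposition~\ref{p.kernel}, each condition fails with probability at most $e^{-c\rho}$. The failure of (i) is an increasing event, while (ii) and (iii) are determined by the weights in the strip.

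Suppose that $G_k$ holds and that $\Sigma_k$ is $\rho$-typical, with $\rho\le\Lambda^C$. As in Corollary~\ref{c.smooth}(1), the cut stays within $\rho^C$ of the origin, where $C\ll C_1$. Also, paths that meet the strip have value at most $\sB+\rho^{C'}$, and the best path through $(\iota_t,t+1)$ has value at least $\sB-\rho^{C'}$. If $\Sigma_k$ is typical for all $\rho\ge\rho_k$, then $G_{k-1}$ holds. Indeed, (i) removes the restriction in (iii), which then controls distances up to $\rho_k^{C_1}/2$, while (i) and (ii) control larger ones.

Let $\mathcal N$ be the event in the definition of $n^b_t$. On $\mathcal N$, one of two things happens w.o.p. The first is that $G_0$ holds and $\Sigma_0$ is $\rho_0$-typical; then $w^{b,R}_t=n^b_t$ for $R=\rho_0^C$. The second is that, for some $k$ and some $\rho\in[\rho_k,\Lambda]$, the event $G_k$ holds and $\Sigma_k$ is $2\rho$-typical but not $\rho$-typical.

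In the second case, the following event $\mathcal A$ occurs: all paths that avoid the strip have value at most $\sB+\rho^C$. Condition on the data of $\Sigma_k$. The event $\mathcal A$ is decreasing, and is independent of the strip. By Harris's inequality,
$$\PP(\mathcal A,\text{ not $\rho$-typical})\le3e^{-c\rho}\PP(\mathcal A)\le6e^{-c\rho}\PP(\mathcal A,\text{ $\rho$-typical})\le6e^{-c\rho}\PP(d_t\le\rho^{C'}).$$
Since $b_k\le\rho^Cb$, this case contributes at most $\rho^Ce^{-c\rho}n_t^{2^ib}$ in conditional mean, where $2^i$ is a fixed power of $\rho$. Sum over $k$ and $\rho$, and take $\rho_0$ large.
\end{proof}

\subsection{The reference system}
Fix $R\ge2$, and work in the units of a slab of scale $b$. From each end of the slab remove a \emph{spike layer}, of the duration given by Lemma~\ref{l.spike}; the parameter $n$ will be chosen last. On what remains, let $h$ start from a source at position $0$, and let $g^\pm$ start from sources at $\pm1$. Each of these profiles is initially $0$ at its source and $-\Lambda^C(1+|z|)$ elsewhere. This floor allows ($*$) to be used, and w.o.p.\ affects nothing at bounded positions. Put $F^\pm=\max(h+g^\pm)$. The \emph{reference system} has initial profile $h$, terminal profile $g^-\vee g^+$, cut at $0$, and level $\ell$.

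Let $t_1<t_2<t_3<t_4$ be the times at distance $\tau(\eta_1b)$ and $2\tau(\eta_1b)$ from its two ends. The \emph{core} is $[t_1,t_4]$. The reference system is tame there up to scale $b/K$. The \emph{strip} is $|z|\le4S$. Consider the following conditions.
\begin{enumerate}
\item[(E1)] $|F^\pm|\le S$.
\item[(E2)] At all times, the forward and backward profiles begun from $8-4|z|$ have sum at most $S-|z|$. Those begun from $3R(1+|z|)$ have sum at most $S+8R|z|$.
\item[(E3)] At time $t_3$, $h+g^\pm\le F^\pm-1$ wherever $\pm z\le0$.
\item[(E4)] At time $t_2$, $h+g^\pm\le F^\pm-1$ for $|z|\ge\eta_0$, and $g^+-g^-$ is constant on $[-\eta_0,\eta_0]$.
\item[(E5)] For each source, all polymers between its $\eta$-neighbourhood and the strip at the nearer end of the core share a vertex. Moving an endpoint from the source to $y$ therefore changes their weight by an amount $\beta(y)$ that does not depend on the other endpoint. Moreover, $|\beta|\le1$.
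\end{enumerate}
Choose $S$ large, and then $\eta_0$, $\eta_1$ and $\eta$ small, in this order. By Lemma~\ref{l.box} and Propositions~\ref{p.kernel} and~\ref{p.coal}, all five conditions hold with probability at least $1/2$.

Let $\Phi$ be the indicator of (E5), multiplied by piecewise linear cutoffs for (E1)--(E4). These equal one when the conditions hold. They vanish when an inequality fails by $1/2$, or when the oscillation of $g^+-g^-$ in (E4) reaches $K^{-11}$. For $\kappa\le1/4$, conditions (E3) and (E4) have the following consequence on $\{\Phi>0\}$:
\begin{equation}\label{e.ends}
\int_{|\ell|\le3S}A^\kappa_{t_3}\,d\ell=1,\qquad A^\kappa_{t_2}=0\text{ unless $\ell$ lies between two values of $g^--g^+$ on $[-\eta_0,\eta_0]$}.
\end{equation}
Indeed, (E3) ensures that the polymer to $+1$ is at a right site at time $t_3$ for $\ell\ge\ell^*-\kappa$. And $A^\kappa_{t_2}\neq0$ requires a left site and a right site in $[-\eta_0,\eta_0]$.

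\subsection{The Harnack inequality}
Put $b_0=b/K^{30}$. Let $Y_s$ be the time translates of a fixed linear combination, with polynomially bounded coefficients, of the observables $\chi$, $\nu^\kappa$ and $n^{b'}$. We require that $\kappa^2,b'\le b_0$, and that the times involved are within $\tau(b_0)$ of $s$. Let $\bar Y_s$ be the mean of $Y_s$ when the \emph{window} $[s-2\tau(b_0),s+2\tau(b_0)]$ is resampled. In the reference system, define
$$\pi(Y)=\int_{|\ell|\le3S\sqrt b}\E\Big[\Phi\sum_s\bar Y_s\Big]d\ell,$$
where the sum is over the windows contained in the core.

\begin{proposition}\label{p.harnack}
Suppose that $\bar Y_s\ge0$, up to a negligible error, in every system that is tame up to scale $b/K$ on the window. Then $c\,\pi(Y)\,w^{b,R}\preceq Y$ with range $b$, where $c>0$ depends on $R$ but not on $Y$ or $b$. Moreover, $c\,w^{b,R}\preceq\nu^1$ with range $b$, for every $b\ge\Lambda^C$.
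\end{proposition}
\begin{proof}
Consider a slab of scale $b$ in the given system. Condition on data that are $(b,R)$-regular at $0$, normalized so that $h(0)=g(0)=0$.

\emph{Step 1: distant paths.}
Let $\mathcal A$ be the event that every path avoiding the strip has value at most $R$. It contains $\{\sF\le R\}$. Let $\omega$ have the law of the weights given $\mathcal A$. By Harris's inequality, it can be coupled with unconditioned weights $\omega'\ge\omega$ that agree with it on the strip. We build the reference system, and the events of Step 2, from $\omega'$.

\emph{Step 2: tuning three spikes.}
Condition on the reference system's weights, with $\Phi>0$. Each source has a \emph{box}: the part of the adjacent spike layer within $\eta$ of it. The middle half of this is its \emph{inner box}. Let $\Gamma_0,\Gamma_-,\Gamma_+$ be the best weights of paths that cross the three boxes, rewarded by the data at the outer end and by $\beta$ at the inner end. Let $\mathcal C$ be the convex event of Lemma~\ref{l.spike}(2) in both layers, with parameters $\eta/2$ and $10R$. Let $\mathcal C'$ be the event that each path in these layers that avoids the inner boxes, visits $u$ and has width $e$, has weight at most $1+|u|-10Re$.

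Fix a large constant $U$, and then a large $n$. Write $p=e^{-Cn}$ for the bound in Lemma~\ref{l.spike}(1). With probability at least $1/2$, the weights outside the inner boxes satisfy $\mathcal C'$ and give the following conditional bounds:
$$\PP(\Gamma_i\le U-3S)\ge1/2,\qquad\PP(\Gamma_i\ge U+3S+1)\ge p,\qquad\PP\big(\mathcal C^c\text{ or some }\Gamma_i>Cn^2\big)\le p^5 .$$
Given these weights, the $\Gamma_i$ are independent.

Now let $G\le1$ be increasing and log-concave, with $G(y_0)\ge1/4$ and $G(y_2)-G(y_1)\ge p/4$. Then $G'\ge p/(16(y_2-y_1))$ on $[y_0,y_1]$. By Pr\'ekopa's theorem, $\Gamma_0$ and $\Gamma_-$ therefore both lie in $[U,U+1]$ with probability at least $p^3$. On at least half of this event, the last event in the display has probability at most $2p^2$ given these two boxes. Apply the same inequality to $G(y)=\PP(\mathcal C,\Gamma_+\le y)$. It shows that $\Gamma_+-\Gamma_-$, restricted to $\mathcal C$, has a density bounded below on $[-3S,3S]$.

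With extra randomness, we may thus select an event $\mathcal T\subset\mathcal C\cap\mathcal C'$ of a fixed conditional probability $c$. On it, $\Gamma_0,\Gamma_-\in[U,U+1]$, and $\ell=\Gamma_+-\Gamma_-$ is uniform on $[-3S,3S]$.

\emph{Step 3: recognizing the reference system.}
Suppose that $\Phi>0$ and that $\mathcal T$ occurs. Call a path \emph{guided} if it stays in the strip and crosses each spike layer inside a box. By (E2) and (E5), the best guided paths to the left and right of the cut have values $\Gamma_0+\Gamma_-+F^-$ and $\Gamma_0+\Gamma_-+F^++\ell$.

Every other path has slack at least $1$ in $\omega$, if $U$ is large. One that avoids the strip has value at most $R$. One that uses two boxes but leaves the strip is controlled by (E1) and the first part of (E2). One that meets the strip but uses at most one box has value at most $U+C(R,S)$, by $\mathcal C$, $\mathcal C'$ and the second part of (E2). (A path that jumps over the strip in a single row loses order $\sqrt b$ in these units, w.o.p.)

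So, in the core, the given system and the reference system at level $\ell$ have the same sites of slack less than $1$. These sites have the same sides, and the same values of $h$ and $g$ up to additive constants. Resample a window with the same new weights in both systems. By Lemma~\ref{l.tame}(2), the two systems w.o.p.\ still agree in this way at all sites of slack at most $\frac12K^{-1/2}$. These sites determine $\nu^\kappa$. By Lemma~\ref{l.tame}(1), they include both neighbours of the cut whenever $n^{b'}$ or $\chi$ is affected by it, so they determine these observables too. Hence $\bar Y_s$ is the same in both systems, up to a negligible error.

\emph{Step 4: conclusion.}
Since $\bar Y_s\ge0$, we may discard all other configurations. In unscaled terms, and up to negligible errors,
$$\E\Big[\sum_s\bar Y_s\Bigm|\text{data}\Big]\ge c\,b^{-1/2}\pi(Y)\PP(\mathcal A)\ge c\,\pi(Y)\tau(b)\,\E\big[w^{b,R}_t\mid\text{data}\big].$$
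Sum over $t\in I$, noting that each $s$ occurs at most $2\tau(b)$ times.

For $Y=\nu^1$, which is non-negative, no resampling is needed: the proof applies with $\bar Y=Y$ and any $b\ge\Lambda^C$. When (E1)--(E5) hold exactly, \eqref{e.ends} shows that the core carries mass one. So $\pi(\nu^1)\ge1/2$.
\end{proof}

\begin{corollary}\label{c.mass}
For each $A$ there is $C_A$ such that, for $\Lambda^C\le b'\le b/K^2$, with range $b$,
\begin{equation}\label{e.absorb}
n^{b'}\preceq C_A\nu^1+K^{-A}n^b .
\end{equation}
Consequently, let a system be tame up to scale $B$ near a time interval of length at most $K^C\tau(B)$, for levels in a range of length at most $K^C\sqrt B$. Then $\int\sum_t\E n^{b'}_t\,d\ell\le C'$ for $\Lambda^C\le b'\le B/K^3$.
\end{corollary}
\begin{proof}
Iterate Lemma~\ref{l.good}, with a large exponent $A'$, until the scale exceeds $b/K$. The total coefficient at scale $2^ib'$ is at most $2^{-(A'-1)i}$. Bound each $w$ term by $C\nu^1$, and each remaining $n$ term by $K^Cn^b$. For the consequence, take $b=B/K$ and use \eqref{e.one} and the trivial bound $n^b\le(\tau(b)\sqrt b)^{-1}$.
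\end{proof}

\subsection{Rarity of persistent ties}
\begin{lemma}\label{l.tie}
Let a system be tame up to scale $B/K$ near a time interval $I$ of length $\tau(B)$, for levels $|\ell|\le K\sqrt B$. Suppose that its sites of slack at most $\sqrt{B/K}$ lie w.o.p.\ within $KB$ of the origin. Let $\mathcal I$ be an interval of these levels, of length at most $K^{-10}\sqrt B$, determined by the weights after $I$. Then, at the first time $t$ of $I$ and for $1\le\kappa\le K^{-3}\sqrt B$,
$$\E\int_{\mathcal I}\kappa^{-1}\one\big(|\sL_t-\sR_t|\le\kappa\big)d\ell\le K^{-1}.$$
\end{lemma}
\begin{proof}
The integrand increases with $t$, so it suffices to bound its average over $t\in I$. Call the distance between the sites that attain $\sL_t$ and $\sR_t$ the \emph{gap}. Put $r_1=\kappa^2\vee\Lambda^C$ and $r_2=B/K^5$.

Let $r_1\le r\le r_2$. Consider a tie with gap at least $r$ whose left site lies in a given interval $J$ of length $r/4$. Let $\mathcal Q$ be the box over the $r/4$-neighbourhood of $J$ that ends at time $t$ and lasts $\tau(r/\Lambda^C)$. Let $\Gamma$ be the best value of a path that crosses $\mathcal Q$ and reaches a left site of $J$. Let $\Gamma'$ be the best value of a path that avoids $\mathcal Q$ and reaches a right site. By Corollary~\ref{c.smooth}(1), $\sL_t=\Gamma$ and $\sR_t=\Gamma'$ w.o.p.

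Condition on the weights outside $\mathcal Q$. We may assume that the profiles at the two ends of $\mathcal Q$ are $(r,\Lambda^C)$-regular at $J$; let $\sB$ be the sum of their values there. Then $|\Gamma-\sB|\le y:=\Lambda^C\sqrt r$ w.o.p. Divide $\mathcal Q$ into boxes of scale $r/\Lambda^{C'}$, with $C'$ large, and impose in each the loss given by Lemma~\ref{l.gain}. By \eqref{e.scale} and Harris's inequality,
$$\PP(\Gamma\le\sB-2y)\ge\exp(-\Lambda^{C''}).$$
The distribution function of $\Gamma$ is log-concave, so its density is at most $\Lambda^Cr^{-1/2}$ above $\sB-y$. The tie therefore has conditional probability at most $\Lambda^C\kappa r^{-1/2}$.

For gaps of at least $r_2$, sum over $CK^6$ intervals $J$ and integrate over $\mathcal I$. The result is at most $\Lambda^CK^{6+5/2-10}$.

For gaps in $[r,2r]$, there are boundedly many choices of $J$, all near the cut. The tie also forces every path avoiding $\mathcal Q$ to have value at most $\sB+2y$. This condition is determined outside $\mathcal Q$, and implies $d_t\le\Lambda^C\sqrt r$ w.o.p. So these gaps contribute at most $\Lambda^Cr^{-1/2}\PP(d_t\le\Lambda^C\sqrt r)$ at each level. Gaps below $r_1$ obey the same bound with $r=r_1$, by Lemma~\ref{l.tame}(1). Average over $t$, integrate over all levels, and apply Corollary~\ref{c.mass}. The result is at most $\Lambda^C\tau(r)/\tau(B)$. Its sum over dyadic $r\le r_2$ is at most $\Lambda^CK^{-5}$.
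\end{proof}

\subsection{The two detectors are proportional}
By a \emph{mixture} we mean a non-negative combination $\nu$ of the $\nu^\kappa$. Its mass $|\nu|$ is the sum of the coefficients.

\begin{proposition}\label{p.ratio}
For $b=\sqrt N$ there are mixtures $\nu_1,\dots,\nu_4$, with tolerances at most $\sqrt b$ and masses at most $\Lambda^C$, such that, with range $Kb$,
\begin{equation}\label{e.inv}
\nu_1\preceq\chi+\nu_2+K^{-1}n^b,\qquad\chi+\nu_3\preceq\nu_4+K^{-1}n^b .
\end{equation}
The numbers $a_-=|\nu_1|-|\nu_2|$ and $a_+=|\nu_4|-|\nu_3|$ satisfy $0\le a_+-a_-\le K^{-c}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{l.tame}(3) and \eqref{e.absorb}, the relations \eqref{e.inv} hold at $b=K^3$, with $\nu_4=\Lambda^C\nu^1$ and the other mixtures zero. Suppose that they hold at a scale $b$, and that $\Theta=a_+-a_-\ge K^{-1/4}$. We will obtain them at $b^+=K^{36}b$, with $\Theta$ reduced by a fixed factor.

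Put $b_1=K^{33}b$. By \eqref{e.nun}, Lemma~\ref{l.good} with a large exponent, and \eqref{e.absorb}, there is a constant $R$ for which
\begin{equation}\label{e.half}
\nu^{\sqrt{b_1}}\preceq2w^{b_1,R}+\tfrac12\nu^1+K^{-2}n^{b^+}.
\end{equation}
Let $I_s$ be the interval of length $\tau(K^3b)$ centred at $s$. For each relation $y\preceq y'$ in \eqref{e.inv}, form $|I_s|^{-1}\big(\sum_{I_s^+}y'-\sum_{I_s}y\big)$. Call the two results $Y_s$ and $Y'_s$. Both satisfy the hypothesis of Proposition~\ref{p.harnack} at scale $b_1$. Their sum is at least the average of $\nu_2+\nu_4-\nu_1-\nu_3$ over $I_s$.

We claim that the average of $\nu^\kappa$ over $I_s$ has $\pi=\E\Phi+O(K^{-1})$. By symmetry, the resampling in the definition of $\pi$ may be applied to $\Phi$ instead. It does not affect (E5). By ($*$) and Corollary~\ref{c.smooth}(1), it w.o.p.\ changes the profiles in (E1)--(E4) by at most $\Lambda^CK^{-15}$, at all times and all polynomially bounded positions. So it changes $\Phi$ by at most $K^{-1}$. By \eqref{e.one}, we may omit the resampling at that cost. By \eqref{e.ends}, the total mass is then one on $\{\Phi>0\}$, less the mass that survives to the first window of the core. Lemma~\ref{l.tie}, applied between this window and $t_2$, bounds the mean of the latter by $2K^{-1}$. This proves the claim.

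Hence $\pi(Y)+\pi(Y')\ge\Theta/2-\Lambda^CK^{-1}$, and one of the two terms is at least $\Theta/5$. Which one is decided by the reference system alone. Suppose that it is $\pi(Y)$. Since $|I_s^+|\le(1+K^{-1})|I_s|$, Proposition~\ref{p.harnack} gives
$$\nu_1+2c\Theta\,w^{b_1,R}\preceq(1+K^{-1})\big(\chi+\nu_2+K^{-1}n^b\big).$$
Insert \eqref{e.half}, and absorb $K^{-1}\chi$ and $K^{-1}n^b$ by Lemma~\ref{l.tame}(3) and \eqref{e.absorb}. This yields
$$\nu_1+c\Theta\,\nu^{\sqrt{b_1}}\preceq\chi+(1+K^{-1})\nu_2+\big(c\Theta/2+\Lambda^CK^{-1}\big)\nu^1+K^{-1}n^{b^+}.$$
So $a_-$ rises by $c\Theta/2-O(\Lambda^CK^{-1})$. The other relation passes to scale $b^+$ by \eqref{e.absorb}, at a cost of $CK^{-1}$ in $a_+$. If instead $\pi(Y')\ge\Theta/5$, the same argument lowers $a_+$.

We may repeat this step $c\sqrt{\log N}$ times before the scale reaches $\sqrt N/K^2$, stopping sooner if $\Theta<K^{-1/4}$. A last use of \eqref{e.absorb} brings the scale to $\sqrt N$. Each step increases the masses by $O(\Theta)$. It multiplies the error per unit time in \eqref{e.order} by at most $\Lambda^C$, so this error remains negligible.
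\end{proof}

\section{Uncovering Brownian motion: the derivation of the main results}\label{s.final}

Let $W$ now denote standard two-sided Brownian motion.

\begin{proposition}\label{p.brown}
There is $\sigma_N\in[0,m]$ with the following property. Let $|m'-m|\le N^{-1/2}$ and $t\ge\tau(K^CN)$, and write $\bar h(z)=h^{m'}_t(z)-h^{m'}_t(0)-m'z$. For every profile $g$ supported in $[-N,N]$,
$$\big|\E\max(\bar h+g)-\E\max(\sigma_NW+g)\big|\le K^{-c}\sqrt N .$$
\end{proposition}
\begin{proof}
\emph{Widening one gap.}
Suppose that the support of $g$ has a gap of length at least $N/K$, and put the cut in it. Normalize both parts of $g$ to have maximum zero, and add a level $\ell$ on the right. Let $\Omega(\ell)$ be the change in $\E\max(\bar h+g)$ when the left part is moved one step left. We claim that, for $0\le\psi\le1$ with Lipschitz constant at most $K/\sqrt N$,
\begin{equation}\label{e.key}
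\int\psi(\ell)\Omega(\ell)\,d\ell=a_-\,\E\psi(\ell^*)+O(K^{-c}).
\end{equation}

By \eqref{e.Omega} and \eqref{e.reg}, levels with $|\ell|>K\sqrt N$ contribute negligibly. Put $B=K^{24}N$. In the coordinates of slope $m'$, give $g$ the floor $-\Lambda^C\sqrt B(1+|z|/B)$, which changes $\Omega$ negligibly. Take $t_0=t-3\tau(B)$ and $t_1=t-\tau(N/K^2)$ in these coordinates. By ($*$), the system is tame up to scale $N/K^C$ near $[t_0,t_1]$, and this remains so at slope $m$. At slope $m'$, it meets the hypotheses of Lemma~\ref{l.tie} near $t_0$, with $\mathcal I$ the entire range of levels.

From time $t-2\tau(N/K^2)$ onwards, paths of slack at most $N^{1/4}$ move by at most $\Lambda^CN/K^2$ w.o.p. Two such paths that end on opposite sides of the gap cannot share a vertex there, so $\chi$ and the relevant $\nu^\kappa$ vanish.

Let $Q'_s$ be defined as $Q_s$ is, with $m'$ in place of $m$. Then $\Omega=\E Q'_t-\E\sF$. By \eqref{e.Omega},
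$$0\le\E Q'_{t_0}-\E\sF\le\E\big[\,|m'-\zeta|\,;\ |\sL_{t_0}-\sR_{t_0}|\le|m'-\zeta|\,\big],$$
and Lemma~\ref{l.tie} bounds the integral of this over $\ell$ by $CK^{-1}$. Next, $Q'_s-Q_s-(m'-m)\one(\sL_s>\sR_s)$ is $O(N^{-1/2})$, and w.o.p.\ vanishes unless $|\ell-\ell^*|\le\Lambda^C$. The indicator here does not depend on $s$. So Lemma~\ref{l.chi} gives
$$\int\psi\,\Omega\,d\ell=\int\psi\sum_{t_0\le s<t_1}\E\chi_s\,d\ell+O(K^{-1}).$$
The truncation of $\chi$ is harmless, since its second moment is polynomially bounded. Now apply \eqref{e.inv}. Each sum of $\nu^\kappa$ telescopes. The terminal term integrates against $\psi$ to $\E\psi(\ell^*)+O(K^{-1})$, and the term near $t_0$ is $O(K^{-1})$ by Lemma~\ref{l.tie}. The terms $K^{-1}n^b$ contribute $O(K^{-1})$, by Corollary~\ref{c.mass}. This proves \eqref{e.key}.

With $\psi=1$, \eqref{e.Omega} shows that $a_-$ is within $O(K^{-c})$ of $[0,m^2/2]$. We may therefore replace it in \eqref{e.key} by $\sigma_N^2/2$, where $\sigma_N\in[0,m]$ does not depend on $m'$ or $g$.

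\emph{Lindeberg replacement.}
Let $k=K^{c'}$ with $c'$ small. Move each point of the support of $g$ to the nearest point of a grid of spacing $N/k$. Then insert an independent Gaussian jump of variance $N/k^2$ in each gap. By \eqref{e.reg}, these changes alter both expectations by at most $C\sqrt{N\log k/k}$.

Now shorten one gap by one site, and add $\sigma_N^2$ to the variance of its jump. Condition on the other jumps. The level has density $O(k/\sqrt N)\,\psi$, for a function $\psi$ as in \eqref{e.key}. The second derivative of $\E\sF$ in $\ell$ is the law of $\ell^*$. So the added variance raises $\int\psi\,\E\sF\,d\ell$ by $\frac12\sigma_N^2\E\psi(\ell^*)+O(K/\sqrt N)$. By \eqref{e.key}, the net change in the expectation is $O(K^{-c}k/\sqrt N)$.

After at most $2N$ steps, every gap has length $N/K$. The support then has diameter at most $2kN/K$, and $\bar h$ may be dropped at a cost of $C\sqrt{kN/K}$. What remains is a Gaussian walk, which can be coupled with $\sigma_NW$ on the original grid with mean error $O(\sqrt{N/k})$.
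\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $b=N/\Lambda^C$ and $\tau=\tau(b)$. Put $g(z)=T((z,0),(0,\tau))$ and
$$G(u)=N^{-1/2}\,\E\max_{|z|\le N}\big(\sigma_NW(z)+uN^{-1/2}z+g(z)\big).$$
Let $|u|\le1$ and $\theta=uN^{-1/2}$. At slope $m+\theta$, the increments $\E J_{t+\tau}-\E J_t$ have Ces\`aro limit zero. In computing one of them, starting points with $|z|>N$ at time $t$ contribute negligibly, by Corollary~\ref{c.smooth}(1). Proposition~\ref{p.brown} and \eqref{e.tilt} therefore give
\begin{equation}\label{e.G}
N^{-1/2}\tau\,\sh(uN^{-1/2})=G(u)+O(K^{-c}).
\end{equation}
At $u=0$ the left side vanishes, while $\E\max g\le-c\sqrt b$ by Lemma~\ref{l.gain}. Hence
\begin{equation}\label{e.sigma}
\sigma_N\ge\Lambda^{-C}.
\end{equation}

By the Cameron--Martin formula, increasing $u$ by $s$ amounts to inserting the factor $\exp(sX/\sigma_N-s^2/\sigma_N^2)$, where $X=N^{-1/2}(W(N)-W(-N))$. So $G$ is smooth, and $|G''|+|G'''|\le\Lambda^C$ on $[-2,2]$. Apply the same formula to the second differences in $u$ of the maximum, which are non-negative. It shows that $G''(u)e^{u^2/\sigma_N^2}$ is log-convex. Thus
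$$G''(u)^2\le CG''(0)G''(2u)\qquad\text{for }|u|\le\sigma_N\wedge1 .$$
By \eqref{e.scale}, \eqref{e.G} and \eqref{e.sigma}, some $u$ in this range has $G''(u)\ge\Lambda^{-C}$. It follows that $G''(0)\ge\Lambda^{-C}$.

Write $q_m(\theta)=D_m(\theta)/\theta^2$. For $u$ of order $K^{-c/3}$, \eqref{e.G} and Taylor's theorem give
$$N^{-3/2}\tau\,q_m(uN^{-1/2})=G''(0)+O\big(\Lambda^Cu+K^{-c}u^{-2}\big)=G''(0)\big(1+O(K^{-c/4})\big).$$
Use this at $u$ and at $u/2$. Since $N$ is arbitrary, we find that for small $\theta$,
$$\frac{q_m(\theta/2)}{q_m(\theta)}=1+O\Big(\exp\big\{-c\sqrt{\log(1/\theta)}\big\}\Big).$$
These errors are summable along $\theta=2^{-j}$. So the positive continuous functions $m\mapsto q_m(2^{-j})$ converge locally uniformly to a positive continuous limit. They also converge to $H''$ as distributions. Hence $H\in C^2(\mu,\infty)$ and $H''>0$.

Since $H(\mu+)=\infty$ and $H\ge\mu$, the map $-H'$ is a $C^1$ diffeomorphism from $(\mu,\infty)$ onto $(0,\infty)$. By concave duality, $\gamma'(\xi)=m$ when $\xi=-H'(m)$. Therefore $\gamma''(\xi)=-1/H''(m)$, which is continuous and negative.
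\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.var}]
Take $m=\gamma'(\xi)$, so that $v=\xi$. The weight $T$ between the sites at position $0$ at times $0$ and $n$ is $M_n-n\gamma(\xi)+O(1)$. Now $\tau(b)\sim b^{3/2}/H''(m)$, so the scale with $\tau(b)\approx n$ has order $n^{2/3}$. Proposition~\ref{p.kernel} gives the bounds on the tails and on the path. With $\E M_n^4\le Cn^4$, these give the upper bounds on the variance and on $-\E T$. Lemma~\ref{l.gain} gives $\E T\le\E J_n\le-cn^{1/3}$. Joining a path from Lemma~\ref{l.spike}(1) to both endpoints by Proposition~\ref{p.kernel}(3) gives $\PP(T\ge0)\ge c$. The lower bound on the variance follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.bm}]
Apply Proposition~\ref{p.brown} to the profile that is zero on $\{0,N\}$, at the parameters $N$ and $N'\in[N,2N]$. This gives $|\sigma_N-\sigma_{N'}|\le CK^{-c}$. So $\sigma_N$ converges to a limit $\sigma$ faster than any power of $1/\log N$, and $\sigma>0$ by \eqref{e.sigma}.

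Since $\tau(K^CN)\le N^2$ for large $N$, the proposition shows that the convex functions $(y_i)\mapsto\E\max_i\big(N^{-1/2}\bar h(Nx_i)+y_i\big)$ converge to their counterparts for $\sigma W$. Their gradients converge too, and these determine the finite-dimensional distribution functions. Tightness follows from \eqref{e.reg}. This proves (1).

For (2), Proposition~\ref{p.kernel} shows that, with high probability, the polymers of both profiles that end in the given interval are within $Rn^{2/3}$ of the origin at time $0$. By Proposition~\ref{p.coal}, they all pass through one vertex if $\eta$ is small. The two profiles then have the same increments.
\end{proof}

\end{document}
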